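\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Umbilical points on real-analytic CR manifolds]{Umbilical points on real-analytic three dimensional CR manifolds: the Carath\'eodory and Loewner bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ebenfelt and Son proved that a compact, strictly pseudoconvex, three dimensional CR manifold with a free, transverse $U(1)$-action has an orbit of umbilical points when the quotient is not a torus. We show that if the manifold is real-analytic and the quotient is a sphere, then there are at least two such orbits. This is the CR analogue of Carath\'eodory's Conjecture, and it applies to boundaries of complete circular domains in $\bC^2$. It follows from the CR analogue of Loewner's Conjecture, which we prove with no symmetry assumption: on a real-analytic CR manifold, an isolated umbilical curve transverse to the contact distribution has index at most one. For every transverse $U(1)$-action, free or not, we then find the least possible number of umbilical orbits of a real-analytic structure, and all finite configurations of such orbits that occur.
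\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $M$ be a connected, strictly pseudoconvex, three dimensional CR manifold. A point of $M$ is {\it umbilical} if Cartan's sixth order invariant $Q$ vanishes there, so that $M$ has unusually high contact with a sphere. Chern and Moser \cite{CM74} asked whether a compact hypersurface in $\bC^2$ must have such points. Ellipsoids do \cite{HJ07}, but the general answer is negative. Ebenfelt, Son and Zaitsev \cite{ESZ18} found three-tori without umbilical points, and Wang and Yue \cite{WY26} recently found strongly convex, real-algebraic spheres without them.

A transverse symmetry changes the picture. Suppose that $M$ is compact and that $U(1)$ acts freely by CR automorphisms, with orbits transverse to the contact distribution. Ebenfelt and Son \cite{ES17} attached a half-integer index to each isolated umbilical orbit and showed that the indices add up to the Euler characteristic of $X:=M/U(1)$. Hence there is at least one umbilical orbit if $X$ is not a torus \cite[Theorem 1.3]{ES17}. They observed that an upper bound of one for the index would give two orbits when $X$ is a sphere, and left both statements open.

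For surfaces in $\bR^3$, the corresponding statements are the conjectures of Loewner and Carath\'eodory. They hold in the real-analytic case by work of Hamburger \cite{Ham}; see also \cite{Bol,Klotz,Ivanov}. Smooth counterexamples were announced in 2026 by Alp\"oge, who credits J.-P. Smith, and were simplified by Ando and Umehara \cite{AU26}. Hamburger's theorem concerns flat Hessians and does not settle the CR problem. In the symmetric case $Q$ is a trace-free Hessian in a curved metric, and curved Hessians can have any index \cite[Section 4.2]{ES17}.

In this paper we prove both CR statements in the real-analytic category. The simplest case improves \cite[Theorem 1.1]{ES17} from one circle to two.

\begin{theorem}\label{MainCirc}
Let $M\subset\bC^2$ be a compact, real-analytic, strictly pseudoconvex hypersurface bounding a complete circular domain. Then $M$ contains at least two circles of umbilical points. There are such $M$ whose umbilical set consists of exactly two circles.
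\end{theorem}

The local result behind this theorem needs no symmetry. By an {\it isolated umbilical curve} we mean a connected real-analytic curve $\Gamma\subset M$ that equals the umbilical set in some neighborhood of itself. If $\Gamma$ is transverse to the contact distribution, then the complex structure of the contact planes orients the small disks transverse to $\Gamma$. Extending the definition in \cite{ES17}, we let the {\it index} $\iota(\Gamma)$ be $-1/2$ times the degree of $Q/|Q|$ on the boundary of such a disk.

\begin{theorem}\label{MainIndex}
Let $M$ be a real-analytic, strictly pseudoconvex, three dimensional CR manifold, and let $\Gamma$ be an isolated umbilical curve transverse to the contact distribution. Then $\iota(\Gamma)\leq 1$.
\end{theorem}

We turn to general transverse CR $U(1)$-actions on a compact $M$. These are taken to be effective, but need not be free. The quotient $X$ is a compact Riemann surface, say of genus $g$. Let $m(O)$ be the order of the stabilizer of an orbit $O$. Let $n_2$ and $n_3$ be the numbers of orbits with $m(O)=2$ and $m(O)\geq3$, respectively, and put
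$$
d:=2-2g-\frac{n_2}{2}.
$$
We call a CR structure on $M$ {\it admissible} if it is real-analytic and strictly pseudoconvex, the given action is CR and transverse for it, and it induces the given complex structure on $X$.

\begin{theorem}\label{MainCount}
Let $M$ be a compact, real-analytic, strictly pseudoconvex, three dimensional CR manifold with a transverse {\rm CR} $U(1)$-action. Unless $n_3=d=0$, the number of umbilical orbits is at least
\begin{equation}\label{bound}
\max\{1,\ n_3,\ \lceil d\,\rceil\}.
\end{equation}
In particular, it is at least two if the action is free and $X$ is a sphere, and also for every transverse action if $M$ is diffeomorphic to $S^3$.

The bound is sharp for every action: some admissible structure has exactly \eqref{bound} umbilical orbits, or none if $n_3=d=0$.
\end{theorem}

The case $n_3=d=0$ occurs only for free actions over a torus, and for actions over a sphere with exactly four exceptional orbits, all of order two. Sharpness is a special case of the following characterization.

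\begin{theorem}\label{MainClass}
Let $M$ be as in Theorem $\ref{MainCount}$, let $O_1,\ldots,O_n$, $n\geq0$, be distinct orbits, and let $\iota_1,\ldots,\iota_n\in\frac12\bZ$. There is an admissible structure with umbilical set $O_1\cup\dots\cup O_n$ and $\iota(O_k)=\iota_k$ if and only if:
\begin{itemize}
\item[(a)] every orbit $O$ with $m(O)\geq 3$ is among the $O_k$;
\item[(b)] $\iota_k\leq1$, and $m(O_k)$ divides $2-2\iota_k$, for every $k$;
\item[(c)] $\displaystyle\sum_{k=1}^n\frac{\iota_k}{m(O_k)}=2-2g-\sum_O\Big(1-\frac1{m(O)}\Big)$.
\end{itemize}
\end{theorem}

The hypotheses cannot be dropped. The spheres in \cite{WY26} have a free $U(1)$-action that is not transverse. Theorems \ref{MainCirc} and \ref{MainIndex} fail for smooth $M$ (Remark \ref{smoothfalse}), although the lower bound \eqref{bound} remains true for smooth $M$ on which $Q$ satisfies a \L ojasiewicz inequality (Remark \ref{smoothtrue}).

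The only property of $Q$ used for Theorem \ref{MainIndex} is the Bianchi identity of Cheng and Lee \cite{CL90}. Like the classical proofs, ours uses Puiseux expansions, and its trapping argument is in the spirit of Bendixson's analysis of sectors. It does not rely on Hamburger's theorem, which it contains as a special case. We do not decide whether $Q$ can be reduced to a flat Hessian, as asked in \cite[Section 4.2]{ES17}.

Section \ref{prelim} collects the facts about $Q$ that we need. The index bound is proved in Section \ref{IndexSection}, and the structures showing sharpness are constructed in Section \ref{Construction}. Section \ref{Proofs} deduces the theorems above.

\section{Preliminaries}\label{prelim}

\subsection{Cartan's tensor near a transverse curve}\label{coords}
Let $M$ be real-analytic and let $\Gamma\subset M$ be a real-analytic curve transverse to the contact distribution. Embed $M$ locally in $\bC^2$. The complexification of $\Gamma$ is a complex curve transverse to the complex tangent of $M$; let $z$ be a holomorphic defining function for it. Together with a real-analytic function $t$ that restricts to a coordinate on $\Gamma$, this gives local coordinates $(z,t)\in\bC\times\bR$ on $M$ with $\Gamma=\{z=0\}$. Since $z$ is a CR function, $T^{1,0}M$ is spanned by a vector field
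\begin{equation}\label{Z}
Z=\partial_z+c(z,t)\,\partial_t,\qquad c(0,t)=0.
\end{equation}
The last condition is achieved by replacing $t$ with $t-2\re(c(0,t)z)$.

Choose the contact form for which $Z$ has Levi norm one, and let $Q=Q_{11}$ be the component of Cartan's tensor in the frame $Z$. A change of frame multiplies $Q$ by a nonvanishing function, so it does not affect the index. The Bianchi identity \cite{CL90} (see also \cite{CE21}) states that
$$
\im\big(\nabla^1\nabla^1Q_{11}-iA^{11}Q_{11}\big)=0,
$$
where $\nabla$ is the Tanaka--Webster connection and $A_{11}$ is its torsion. In our frame, $\nabla^1$ is $\bar Z$ plus a term of order zero. Therefore
\begin{equation}\label{Bianchi}
\im\big(\bar Z^2Q+a\bar ZQ+bQ\big)=0
\end{equation}
for some complex-valued real-analytic functions $a$ and $b$.

\subsection{Transverse $U(1)$-actions}\label{actions}
Let $M$ be compact, with a transverse CR $U(1)$-action. If $M$ is real-analytic then so is the action, because it preserves the real-analytic parallelism of \cite{CM74}. A slice at an orbit $O$ is a disk with a holomorphic coordinate $z$, on which the stabilizer acts by the $m(O)$-th roots of unity. These disks make $X$ an orbifold. Let $\theta$ be the contact form that equals one on the generator of the action. Reversing the action if necessary, we have $d\theta=ie^{u}dz\wedge d\bar z$, and $e^u|dz|^2$ is a conformal orbifold metric on $X$.

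Put $D=\partial/\partial z$. By the local computation in \cite[Section 4]{ES17}, $Q$ is a nonvanishing multiple of
\begin{equation}\label{P}
\begin{aligned}
Pu&:=e^{2u}D\big(e^{-u}D(e^{-u}D\bar Du)\big)\\
&=D^3\bar Du-3(Du)D^2\bar Du+\big(2(Du)^2-D^2u\big)D\bar Du.
\end{aligned}
\end{equation}
Moreover, $\Xi:=e^{-u}Pu\,dz^2$ is $-1/2$ times the $(2,0)$-part of the Hessian of the Gauss curvature. Thus $\Xi$ is a globally defined quadratic differential, for any conformal orbifold metric on $X$.

Suppose that $\Xi\neq0$ in a punctured neighborhood of the point $O\in X$. Put $m=m(O)$, and set $\iota(O)=0$ if $O$ is not umbilical. A coordinate on the underlying Riemann surface is $w=z^m$, and $dw^2=m^2z^{2m-2}dz^2$. The index of $\Xi$ in the coordinate $w$ is therefore
\begin{equation}\label{iotaX}
\iota_X(O)=1-\frac{1-\iota(O)}{m}\in\tfrac12\bZ .
\end{equation}
Hence $m$ divides $2-2\iota(O)$. In particular, orbits with $m\geq3$ are umbilical. If $\Xi$ has finitely many zeros, then the Poincar\'e--Hopf theorem gives, as in \cite[Theorem 3.1]{ES17},
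\begin{equation}\label{PH}
\sum_O\iota_X(O)=2-2g.
\end{equation}
By \eqref{iotaX}, this is condition (c) of Theorem \ref{MainClass} for the zeros of $\Xi$.

\section{An index bound for isolated umbilical curves}\label{IndexSection}

\begin{theorem}\label{PDEthm}
Let $a,b,c,Q$ be complex-valued real-analytic functions near $0\in\bC\times\bR$ satisfying \eqref{Z} and \eqref{Bianchi}. Assume that the zero set of $Q$ is $\{z=0\}$. Let $\iota$ be $-1/2$ times the degree of $Q/|Q|$ on a small circle on which $|z|$ and $t$ are constant. Then $\iota\leq1$.
\end{theorem}

The case $a=b=c=0$, $Q=f_{zz}$ with $f(z,\bar z)$ real, is the classical real-analytic Loewner bound.

Throughout this section we assume, for a contradiction, that $\iota>1$. We put $z=re^{i\vt}$ and work on the simply connected set
$$
W:=\{(r,\vt,t)\colon 0<r<r_0,\ \vt\in\bR,\ t\in I\},
$$
where $I$ is an open interval. On $W$ we write
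$$
Q=\rho e^{-2i\phi},\quad\rho>0,\qquad \psi:=\phi-\vt .
$$
Then $\psi$ increases by $2\pi(\iota-1)>0$ when $\vt$ increases by $2\pi$.

The idea is as follows. As $\vt$ increases, the direction $e^{i\phi}$ has to pass through the radial direction and later through the angular one. Lemma \ref{trap} shows that a certain quantity $\ell$ is positive at the first passage and negative at the second. Lemma \ref{between} shows that $e^{i\phi}$ must then leave, somewhere in between, the quadrant bounded by these two directions. This produces a closer pair of passages, which cannot go on indefinitely.

\subsection{The equation in a moving frame}
For $\xi\in\bC$, put
$$
\partial_\xi:=\xi Z+\bar\xi\bar Z,\qquad \omega(\partial_\xi):=2\re\big(\xi(\bar ZQ+aQ)\big).
$$
Given a real function $\chi=\vt+\sigma$, the {\it frame with angle $\chi$} consists of $T:=\partial_{e^{i\chi}}$ and $N:=\partial_{ie^{i\chi}}$. It satisfies
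$$
T+iN=2e^{-i\chi}\bar Z,\qquad Tr=\cos\sigma,\qquad Nr=-\sin\sigma.
$$
Define real functions $A,B$ by $e^{2i\chi}Q=A-iB$. We write $\{A,B\}$ for any linear combination of $A$ and $B$ whose coefficients are real-analytic functions of $z$, $t$ and $e^{i\chi}$. The real and imaginary parts of
$$
2e^{i\chi}\bar ZQ=(T+iN)(A-iB)-2i(T\chi+iN\chi)(A-iB)
$$
give
\begin{equation}\label{omega}
\begin{aligned}
\omega(T)&=TA+NB+2A\,N\chi-2B\,T\chi+\{A,B\},\\
\omega(N)&=TB-NA+2A\,T\chi+2B\,N\chi+\{A,B\}.
\end{aligned}
\end{equation}
Put $\hat T=rT$, $\hat N=rN$, $k=\hat T\chi$, $h=\hat N\chi$, and
$$
\ell:=r\big(\omega(T)+TA\big),\qquad \nu:=r\big(\omega(N)+NA\big).
$$
With $c_0:=4\im\bar Zc$, we claim that
\begin{align}
\ell&=\hat NB+2(\hat T+h)A-2kB+r\{A,B\},\label{E1}\\
\nu&=(\hat T+2h)B+2kA+r\{A,B\},\label{E2}\\
\hat N\ell&=(\hat T+h-\cos\sigma)\nu+(k-\sin\sigma)\ell+r^2\{A,B\}+r^2c_0\,\partial_tA.\label{E3}
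\end{align}
The first two equations restate \eqref{omega}. For the third, let $F=\bar ZQ+aQ+ZA$. Then $2e^{i\chi}F=(\ell-i\nu)/r$, and so
$$
4\im\bar ZF=N(\ell/r)-T(\nu/r)-(T\chi)\,\ell/r-(N\chi)\,\nu/r .
$$
On the other hand, \eqref{Bianchi} and $[\bar Z,Z]=2i(\im\bar Zc)\partial_t$ give
$$
4\im\bar ZF=4\im\big((\bar Za-b)Q\big)+c_0\,\partial_tA.
$$
Equating the two expressions and multiplying by $r^2$ proves \eqref{E3}.

We denote by $e_1,e_2$ the frame with angle $\phi$. In this frame $A=\rho$ and $B=0$, so \eqref{omega} becomes
\begin{equation}\label{omegae}
\omega(e_1)=e_1\rho+2\rho\,e_2\phi+O(\rho),\qquad
\omega(e_2)=-e_2\rho+2\rho\,e_1\phi+O(\rho).
\end{equation}

\subsection{Sheets and walls}
To {\it shrink} means to decrease $r_0$ and to replace $I$ by a nonempty, relatively compact open subinterval, which need not contain $0$. This does not change $\iota$. We shall shrink finitely many times, usually without comment.

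A {\it Puiseux function} is a function of $(r,t)$ that is real-analytic in $(r^{1/q},t)$ near $\{0\}\times\bar I$, for some integer $q\geq1$. After shrinking, a nonzero Puiseux function is a power of $r$ times a unit, that is, a Puiseux function that vanishes nowhere, even at $r=0$. In particular, a real one has constant sign.

A {\it sheet} is a surface $\vt=\gamma(r,t)$ in $W$, where $\gamma$ is a real Puiseux function. After shrinking, two given sheets are either equal or strictly ordered. On a sheet, $Q$ is a power of $r$ times a unit, so $\rho$, $\phi$ and $\psi$ restrict to Puiseux functions.

We use the following standard fact. {\it If $F\not\equiv0$ is real-analytic in $(r,\vt,t)$ up to and including $r=0$, and $2\pi$-periodic in $\vt$, then after shrinking its zeros in $W$ form finitely many sheets modulo $2\pi$.} To see this, we may take $F$ real. Divide it by the largest possible power of $r$, and choose $t$ with $F(0,\cdot,t)\not\equiv0$. Near each zero of $F(0,\cdot,t)$, Weierstrass preparation replaces $F$ by a monic polynomial in $\vt$, which we may take without multiple factors. After shrinking, its discriminant is a power of $r$ times a unit. Its roots are then Puiseux functions, by Puiseux's theorem with parameters (see, e.g., \cite{Paw}). After shrinking again, each root is either real or nowhere real for $r>0$.

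The frame with angle $\vt$ has the form
\begin{equation}\label{polar}
\partial_r+rc_1\partial_t,\qquad r^{-1}\partial_\vt+rc_2\partial_t,
\end{equation}
with $c_1,c_2$ real-analytic in $(r,\vt,t)$. Along a sheet $\gamma$ we use the {\it adapted frame}, whose angle $\chi=\vt+\sigma$ is given by
\begin{equation}\label{sigma}
\sigma=\arctan\frac{r\gamma_r+r^2c_1\gamma_t}{1-r^2c_2\gamma_t}.
\end{equation}
Then $\sigma\to0$ as $r\to0$, the vector $T$ is tangent to the sheet, and $N(\vt-\gamma)>0$. We set
$$
\Psi(\gamma):=\phi-\chi=\psi-\sigma\quad\text{on }\gamma.
$$
This is a Puiseux function, so we may assume that each of $\Psi(\gamma)$ and $\Psi(\gamma)-\pi/2$ is positive, negative or identically zero. In the adapted frame,
\begin{equation}\label{AB}
A=\rho\cos2\Psi,\qquad B=\rho\sin2\Psi,\qquad e_1=\cos\Psi\,T+\sin\Psi\,N.
\end{equation}
The function $\ell$ is also defined on each sheet, since its definition differentiates $A$ only along $T$.

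By the \L ojasiewicz inequality \cite{BM88}, there is $L>0$ with $\rho\geq r^L$ for small $r$. Fix $\eps\in(0,\pi/4)$ such that
\begin{equation}\label{eps}
\cos\eps-2\sin\eps-2L\sin^2\eps>3/4 .
\end{equation}
Consider the functions
\begin{equation}\label{list}
\sin(\psi\pm\eps),\qquad re_1\rho-\rho/2,\qquad e_2\phi,\qquad re_1\phi\pm1,
\end{equation}
together with the same functions formed from $(-Q,\phi-\pi/2)$ in place of $(Q,\phi)$. They are real-analytic on $W$. They are also algebraic over the ring of periodic functions that are real-analytic up to $r=0$, because $\rho^2=Q\bar Q$, $Qe^{4i\phi}=\bar Q$, and derivatives of algebraic functions are algebraic. Each of them that is not identically zero satisfies a polynomial equation over this ring with nonzero constant term, and can vanish only where that term does.

Consequently there is a family of disjoint sheets, finite modulo $2\pi$, such that between two consecutive ones each of these functions is positive, negative or identically zero. We call these sheets {\it walls}. Since $\psi$ is not constant, it can take the values $\pm\eps$ and $\pi/2\pm\eps$ only on walls.

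\subsection{The sign of $\ell$ at a passage}

\begin{lemma}\label{trap}
Let $\gamma<\gamma'$ be sheets with no wall strictly between them, and assume that $\Psi(\gamma)\leq0<\Psi(\gamma')$. Then, after shrinking, $|\psi|\leq\eps$ and $\ell\geq\rho/2$ on both sheets.
\end{lemma}

\begin{proof}
Let $\Omega$ be the open region between the sheets. One of $\psi>\eps$, $\psi<-\eps$, $|\psi|<\eps$ holds throughout $\Omega$. Since $\Psi-\psi\to0$ on both sheets, the hypothesis excludes the first two.

Consider the flow of $v=-re_1$, with time $\tau\geq0$. By \eqref{AB}, $v$ points into $\Omega$ along $\gamma'$. Along $\gamma$ it either points into $\Omega$ or is everywhere tangent. In $\Omega$ we have $vr=-r\cos\psi\leq-3r/4$ and $vt=O(r^2)$. Take a small ball in $\Omega$ on which $r$ is small and $t$ is near the midpoint of $I$. The trajectories starting in this ball stay in $\Omega$ for all $\tau\geq0$, and along them
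\begin{equation}\label{decay}
r=O(e^{-3\tau/4}).
\end{equation}
We claim that in $\Omega$
\begin{equation}\label{three}
re_1\rho\geq\rho/2,\qquad |re_1\phi|\leq1,\qquad e_2\phi\geq0 .
\end{equation}
By the choice of the walls, an inequality that fails at one point of $\Omega$ fails everywhere in $\Omega$.

If the first fails, then $\rho e^{\tau/2}$ increases along trajectories. This contradicts \eqref{decay}, since $\rho=O(r)$. If the second fails, then $\phi$ is unbounded along trajectories, whereas $\phi=\vt+\psi$ is bounded in $\Omega$. Suppose that the third fails. With respect to the volume element $r\,dr\,d\vt\,dt$ we have $\operatorname{div}e_1=e_2\phi+O(r)$, so
$$
\operatorname{div}v=-\cos\psi-re_2\phi+O(r^2)\geq-5/4 .
$$
The image of the ball at time $\tau$ then has volume at least a constant times $e^{-5\tau/4}$. But \eqref{decay} shows that this volume is $O(e^{-3\tau/2})$. This proves \eqref{three}.

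By continuity, \eqref{three} and $|\psi|\leq\eps$ hold on both sheets. On either one we have $T=\cos\Psi\,e_1-\sin\Psi\,e_2$ and $A=\rho-2\rho\sin^2\Psi$. By \eqref{omegae}, the terms with $e_2\rho$ cancel in $\omega(T)+T\rho$, and we get
$$
\ell=2\cos\Psi\,re_1\rho+2\rho\,(\cos\Psi\,re_2\phi-\sin\Psi\,re_1\phi)-\hat T(2\rho\sin^2\Psi)+O(r\rho).
$$
On the sheet, $\rho$ is $r^j$ times a unit with $j\leq L$, and $\hat T=\cos\sigma\,r\partial_r+O(r^2)\partial_t$ in the coordinates $(r,t)$. Hence $\hat T\rho/\rho\to j$ and $\hat T\Psi\to0$. With \eqref{three}, this gives
$$
\ell\geq\rho\big(\cos\eps-2\sin\eps-2L\sin^2\eps-o(1)\big),
$$
and the lemma follows from \eqref{eps}.
\end{proof}

\subsection{The region between two passages}

\begin{lemma}\label{between}
Let $\alpha<\beta$ be sheets such that $\ell\geq\rho/2$ on $\alpha$ and $\ell\leq-\rho/2$ on $\beta$. Then, after shrinking, there is a sheet strictly between $\alpha$ and $\beta$ on which $B<0$.
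\end{lemma}

\begin{proof}
The width $\eta:=\beta-\alpha$ is $r^p$ times a positive unit, for some $p\geq0$. We fill the region between $\alpha$ and $\beta$ with the sheets
$$
\gamma=\alpha+s\eta,\qquad 0\leq s\leq1,
$$
and use the frame that is adapted to each of them. We take $(r,s,t)$ as coordinates, and write $\delta$ and $\partial_t'$ for $r\partial_r$ and $\partial_t$ at fixed $s$. Then $\partial_\vt=\eta^{-1}\partial_s$, while the operators $r\partial_r$ and $\partial_t$ at fixed $\vt$ become $\delta-(\delta\gamma)\partial_\vt$ and $\partial_t'-\gamma_t\partial_\vt$. From \eqref{polar} and \eqref{sigma} we obtain
\begin{equation}\label{TN}
\begin{aligned}
\hat T&=\cos\sigma\,\delta+r^2(c_1\cos\sigma+c_2\sin\sigma)\,\partial'_t,\\
\hat N&=U\partial_\vt-\sin\sigma\,\delta+r^2(c_2\cos\sigma-c_1\sin\sigma)\,\partial_t',
\end{aligned}
\end{equation}
where $U=(1-r^2c_2\gamma_t)/\cos\sigma$.

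The functions $A,B,\ell,\nu$ are convergent series in $r^{1/q}$, with coefficients real-analytic in $(s,t)$. For such a series $f$, let $\|f\|$ denote the lowest power of $r$ that occurs in it, with $\|0\|=0$. The symbols $O$ and $o$ refer to $r\to0$. Applying $\delta$, $\partial'_t$ or $\int_0^1ds$ to $f$ gives a series that is $O(\|f\|)$.

It suffices to show that $B\not\equiv 0$ and that its leading coefficient is negative at some $(s,t)$. Indeed, we can then take $0<s<1$ and shrink $I$ around $t$.

\smallskip
{\it Case 1: $p=0$.} Here $\eta$ is a unit. We have $\sigma=o(1)$, $k=o(1)$, $h=1+o(1)$ and $U=1+o(1)$. Let $\|Q\|=r^n$. Then $n>0$, because $Q$ vanishes at $z=0$. Let $A_0,B_0,\ell_0$ be the coefficients of $r^n$ in $A,B,\ell$, and let a prime denote $\eta(0,t)^{-1}\partial_s$. Equations \eqref{E1}--\eqref{E3} give
$$
\ell_0=B_0'+2(n+1)A_0,\qquad \ell_0'=n(n+2)B_0 .
$$
By hypothesis, $\ell_0\geq0$ at $s=0$ and $\ell_0\leq0$ at $s=1$. If $B_0\geq0$ everywhere, then $\ell_0\equiv0$, hence $B_0\equiv0$ and $A_0\equiv0$. This contradicts the choice of $n$.

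\smallskip
{\it Case 2: $p>0$.} We first simplify \eqref{E1}--\eqref{E3}. Put $y=\vt-\alpha=s\eta$. Let $\cC$ be the ring of real-analytic functions of $(r^{1/q},y,t)$ near $r=y=0$, and let $\cC_0=r^{1/q}\cC$. We have
$$
\delta y=y\,\frac{\delta\eta}{\eta},\qquad \partial'_ty=y\,\frac{\eta_t}{\eta},\qquad \partial_\vt y=1,\qquad \frac{\delta\eta}{\eta}=p+o(1).
$$
So $\delta$, $\partial'_t$ and $\partial_\vt$ preserve $\cC$ and $\cC_0$, and all coefficients in \eqref{TN} and \eqref{E1}--\eqref{E3} lie in $\cC$. Modulo $\cC_0$, the operator $\delta$ acts as $py\partial_y$, and
$$
\sigma\equiv\arctan(py),\qquad\chi\equiv\alpha(0,t)+y+\arctan(py).
$$
Therefore, modulo $\cC_0$,
\begin{equation}\label{coeffs}
U\equiv1+O(y),\qquad h\equiv p+1+O(y),\qquad k\equiv p(p+1)y+O(y^2).
\end{equation}
Replacing a coefficient by its value at $y=0$, which is independent of $s$, makes an error $O(\eta)$. If the coefficient lies in $\cC_0$, the error is $o(\eta)$.

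Let $\cE$ stand for any linear differential operator in $\delta$ and $\partial_t'$ whose coefficients are Puiseux functions that are $o(1)$. Such an operator commutes with integration in $s$, and $\cE f=o(\|f\|)$. By \eqref{coeffs}, equation \eqref{E2} reads
\begin{equation}\label{F2}
\nu=(\delta+2p+2)B+2p(p+1)s\eta A+\cE A+o(\|B\|+\eta\|A\|).
\end{equation}
The last term of \eqref{E3} contains $-r^2c_0\gamma_t\partial_\vt A$. To absorb it, we set
$$
\tilde\ell:=\ell+\kappa A,\qquad \kappa:=r^2c_0\gamma_t/U\in\cC_0 .
$$
Now divide \eqref{E1} and \eqref{E3} by $U$ and substitute $\ell=\tilde\ell-\kappa A$. The operator acting on $\nu$ is $\delta+p+\cE$, up to coefficients that are $O(\eta)$. Every operator in $\delta,\partial_t'$ with coefficients in $\cC_0$ sends $A$ to $\cE A+o(\eta\|A\|)$. Using \eqref{F2}, we arrive at
\begin{align}
\eta^{-1}\partial_sB&=-2(\delta+p+1+\cE)A+O\big(\|\tilde\ell\|+\|B\|+\eta\|A\|\big),\label{F1}\\
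\eta^{-1}\partial_s\tilde\ell&=(\delta+p)\big[(\delta+2p+2)B+2p(p+1)s\eta A\big]\label{F3}\\
&\qquad+\cE A+O(\|\tilde\ell\|)+o\big(\|B\|+\eta\|A\|\big).\notag
\end{align}

Next we compare the sizes of $A$, $B$ and $\tilde\ell$. Since $\kappa=o(1)$, we have $\tilde\ell\geq\rho/3$ at $s=0$ and $\tilde\ell\leq-\rho/3$ at $s=1$. Thus
\begin{equation}\label{mu}
\mu:=\tilde\ell|_{s=0}-\tilde\ell|_{s=1}>0,\qquad B|_{s=0}=O(\mu),\qquad B|_{s=1}=O(\mu).
\end{equation}
As $\tilde\ell$ changes sign on $0\leq s\leq1$, we have $\|\tilde\ell\|=O(\|\partial_s\tilde\ell\|)$. So \eqref{F3} gives
$$
\|\tilde\ell\|=O(\eta\|B\|)+o(\eta\|A\|).
$$
From \eqref{F1} and \eqref{mu} we get $\|B\|=O(\|\tilde\ell\|+\eta\|A\|)$. Together these estimates yield
$$
\|B\|=O(\eta\|A\|),\qquad \|\tilde\ell\|=o(\eta\|A\|),\qquad \mu=o(\eta\|A\|).
$$
In particular $A\not\equiv0$, since $Q\neq0$. Let $\|A\|=r^n$, and write
$$
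A=r^n\big(A_0(s,t)+o(1)\big),\qquad B=\eta r^n\big(B_0(s,t)+o(1)\big).
$$
By \eqref{F1} and \eqref{mu},
\begin{equation}\label{B0}
\partial_sB_0=-2(n+p+1)A_0,\qquad B_0|_{s=0}=B_0|_{s=1}=0 .
\end{equation}
Hence $B_0\not\equiv0$.

Suppose that $B_0\geq0$ everywhere. After shrinking, $J(t):=\int_0^1B_0\,ds$ is positive on $\bar I$. Integration by parts in \eqref{B0} gives
$$
\int_0^1sA_0\,ds=\frac{J}{2(n+p+1)} .
$$
The term $\cE A$ in \eqref{F3} can be much larger than the other terms, but its mean over $s$ is negligible. To see this, let $\langle A\rangle=\int_0^1A\,ds$. Integrating \eqref{F1} and using \eqref{mu}, we find
$$
\eta\,(\delta+p+1+\cE)\langle A\rangle=O(\mu+\eta^2r^n).
$$
The operator $\delta+p+1+\cE$ multiplies the leading term of a series by a positive number. Hence $\eta\langle A\rangle=O(\mu+\eta^2r^n)$, and so $\eta\,\cE\langle A\rangle=o(\mu+\eta^2r^n)$ for every $\cE$. We now multiply \eqref{F3} by $\eta$ and integrate in $s$:
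$$
-\mu=(n+2p)\Big(n+3p+2+\frac{p(p+1)}{n+p+1}\Big)J\,\eta^2r^n+o(\mu+\eta^2r^n).
$$
This is impossible, because $\mu>0$ and $J>0$. So $B_0$ is negative somewhere.
\end{proof}

\subsection{Proof of Theorem \ref{PDEthm}}
Call a pair of sheets $\gamma<\gamma'$ {\it crossing} if $\Psi(\gamma)<0$ and $\Psi(\gamma')>\pi/2$. The function $\psi$ is bounded on the sheet $\vt=0$, and it gains $2\pi(\iota-1)>0$ with each turn. So the constant sheets $-2\pi j$ and $2\pi j$ form a crossing pair when the integer $j$ is large. Only finitely many walls lie between them. It therefore suffices to show that every crossing pair gives, after shrinking, another one with fewer walls strictly between its sheets.

Let $\gamma=\gamma_0<\gamma_1<\dots<\gamma_l=\gamma'$ list a crossing pair and the walls between. Let $j$ be the first index with $\Psi(\gamma_j)>0$, and let $j'\geq j$ be the first index with $\Psi(\gamma_{j'})>\pi/2$. By Lemma \ref{trap},
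$$
|\psi|\leq\eps,\quad \ell\geq\rho/2\qquad\text{on }\gamma_{j-1}\text{ and }\gamma_j.
$$
Replacing $(Q,\phi)$ by $(-Q,\phi-\pi/2)$ preserves \eqref{Bianchi}, subtracts $\pi/2$ from $\psi$ and $\Psi$, and changes the sign of $\ell$. So Lemma \ref{trap} also gives
$$
|\psi-\pi/2|\leq\eps,\quad \ell\leq-\rho/2\qquad\text{on }\gamma_{j'-1}\text{ and }\gamma_{j'}.
$$
These two pairs have no sheet in common. Hence $\alpha:=\gamma_j$ and $\beta:=\gamma_{j'-1}$ are walls with $\gamma<\alpha<\beta<\gamma'$.

By Lemma \ref{between} and \eqref{AB}, there is a sheet $\gamma''$ with $\alpha<\gamma''<\beta$ and $\sin2\Psi(\gamma'')<0$. Thus either $\Psi(\gamma'')<0$ or $\Psi(\gamma'')>\pi/2$. In the first case, $\gamma''<\gamma'$ is a crossing pair that no longer encloses $\alpha$. In the second, $\gamma<\gamma''$ is a crossing pair that no longer encloses $\beta$. This completes the proof. \qed

\section{Structures with prescribed umbilical orbits}\label{Construction}

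In this section we show that the index bound cannot be supplemented by further restrictions. The tool is a periodic function modeled on the seeds of Alp\"oge and of Ando and Umehara \cite{AU26}. The idea of adding such a function at high frequency, so that its contribution to Cartan's tensor omits a half-line, is taken from Wang and Yue \cite{WY26}.

With $z=x+iy$, let
$$
V:=\cos x\cos y+w(x)-w(y),\qquad w(x):=\tfrac18\cos2x+\tfrac1{256}\cos4x,
$$
and put $G:=D^3\bar DV$. Then
$$
16\,G=w^{(4)}(x)+w^{(4)}(y)+4i\sin x\sin y.
$$
The function $w^{(4)}(x)=2\cos2x+\cos4x$ is at least $-3/2$, and it equals $3$ when $\sin x=0$. Hence $G$ is positive wherever it is real. Since its range is compact, there is $\eps_0>0$ such that
\begin{equation}\label{seed}
G\neq0\quad\text{and}\quad|\arg(-G)|>\eps_0\quad\text{everywhere}.
\end{equation}

\begin{lemma}\label{cancel}
Let $\Delta$ be a Riemann surface diffeomorphic to an open disk, with a smooth conformal metric. If $\Xi$ has finitely many zeros and their indices add up to zero, then the metric can be changed conformally on a compact set so that $\Xi$ has no zeros.
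\end{lemma}

\begin{proof}
Identify $\Delta$ with the unit disk or the plane. Let $\Delta_0\subset\Delta$ be a closed round disk containing the zeros in its interior. On $\partial\Delta_0$ the function $\arg Pu$ is single-valued, so it differs by less than $\eps_0$ from $\im f$ for some holomorphic polynomial $f$. Let $\zeta$ be a primitive of $e^{f/2}$. From now on we express the metric and $P$ in the local coordinate $\zeta$. Since $d\zeta^2=e^fdz^2$, we then have $Pu\neq0$ and $|\arg Pu|\leq\eps_0$ on a closed collar of $\partial\Delta_0$ in $\Delta_0$.

Choose a smooth function $\lambda\geq0$, compactly supported in the interior of $\Delta_0$, with $\lambda\min|G|>|Pu|$ on the closure of the complement of the collar. By \eqref{seed} and compactness, $|Pu+\lambda G_*|$ has a positive lower bound on $\Delta_0$, uniformly over all values $G_*$ of $G$. The nonlinear terms in \eqref{P} involve derivatives of order at most three. Therefore, as $K\to\infty$,
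$$
P\big(u+K^{-4}\lambda V(K\zeta)\big)=Pu+\lambda G(K\zeta)+O(1/K),
$$
and this has no zeros for large $K$.
\end{proof}

\begin{proposition}\label{realize}
Conditions {\rm(a)--(c)} of Theorem $\ref{MainClass}$ are sufficient. If $M$ is the unit sphere with its standard action, then the resulting structure is that of the boundary of a complete circular domain.
\end{proposition}

\begin{proof}
{\it Step 1: local models.} Mark the points $O_1,\ldots,O_n$ of $X$, and also the remaining points with $m>1$. The latter have $m=2$ by (a). Near $O_k$, put $j=2-2\iota_k\geq0$ and
$$
u=|z|^6\quad(j=0),\qquad u=|z|^4\re z^j\quad(j\geq1).
$$
By (b), $u$ is invariant under the stabilizer. The lowest order term of $Pu$ is $18\bar z^2$ if $j=0$, and $j(j+1)(j+2)z^{j-1}\bar z$ if $j\geq1$. So $Pu$ has an isolated zero of index $\iota_k$. Near the other marked points take $u=\re(z^3\bar z)$, for which $Pu(0)=3$. Extend these models to a smooth conformal orbifold metric on $X$.

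{\it Step 2: removing the other zeros.} The unmarked zeros of $\Xi$ form a compact subset of the complement $X'$ of the marked points. At any $z_0\in X'$, adding to $u$ a cutoff of $\re\big(\xi(z-z_0)^3(\bar z-\bar z_0)\big)$, with $\xi\in\bC$, adds $3\xi$ to $Pu(z_0)$. By Sard's theorem, a generic small sum of finitely many such perturbations makes the unmarked zeros nondegenerate, hence finite in number. Since $X'$ is connected, they lie in a single open disk in $X'$. Their indices add up to zero by \eqref{PH} and (c), so Lemma \ref{cancel} removes them.

{\it Step 3: approximation.} The new metric is $e^f$ times the original one, where $f$ is a smooth invariant function on $M$. Real-analytic functions are dense in $C^\infty(M)$, and by averaging the same holds for invariant functions. A dense subspace is also dense in every closed affine subspace of finite codimension. We can therefore approximate $f$ by real-analytic invariant functions with the same jets as $f$, up to any fixed order, at the marked points. Near these points $|Pu|$ is bounded below by a power of $|z|$. So if the order is high and the approximation is close, the zeros of $\Xi$ and their indices do not change. We may thus assume that $f$ is real-analytic.

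{\it Step 4: the CR structure.} Adding a constant to $f$ does not change $Pu$, so we may assume $\int_X(e^f-1)\,d\theta=0$. We solve $i\partial\bar\partial F=(e^f-1)\,d\theta$ for a real function $F$ on the compact orbifold $X$. By ellipticity, $F$ is real-analytic. The invariant form $\theta'=\theta+\frac i2(\bar\partial F-\partial F)$ equals one on the generator, and $d\theta'=e^fd\theta$. Lifting the complex structure of $X$ to $\ker\theta'$ gives an admissible structure with the required metric, and hence with the required umbilical set. When $M$ is the unit sphere, this is the structure of the hypersurface
$$
(|z_1|^2+|z_2|^2)\,e^{F([z_1:z_2])}=1,
$$
which bounds a complete circular domain.
\end{proof}

\section{Proofs of the main results}\label{Proofs}

Theorem \ref{MainIndex} is Theorem \ref{PDEthm} applied in the coordinates of Section \ref{coords}.

\begin{proof}[Proof of Theorem $\ref{MainClass}$]
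Conditions (a), (c) and the divisibility in (b) are necessary by Section \ref{actions}. The inequality $\iota_k\leq1$ is necessary by Theorem \ref{MainIndex}. Sufficiency is Proposition \ref{realize}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{MainCount}$]
We may assume that the number $n$ of umbilical orbits is finite. By Section \ref{actions}, $n\geq n_3$. By Theorem \ref{MainIndex} and \eqref{iotaX}, each umbilical orbit contributes at most $1$ to the sum \eqref{PH}. A non-umbilical orbit contributes $1/2$ if $m=2$ and $0$ if $m=1$. Hence $2-2g\leq n+n_2/2$, that is, $n\geq d$. If $n=0$, then $n_3=0$ and \eqref{PH} says that $d=0$. This proves the bound \eqref{bound}.

For a free action over a sphere, $d=2$. If $M$ is diffeomorphic to $S^3$, then $g=0$ and the exceptional orbits, of which there are at most two, have coprime orders \cite{Seifert}. Thus $n_2\leq1$ and $\lceil d\,\rceil=2$.

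It remains to prove sharpness. If $n_3=d=0$, apply Theorem \ref{MainClass} with $n=0$. Otherwise let $n$ be the number \eqref{bound}. Let $O_1,\ldots,O_n$ consist of the $n_3$ orbits with $m\geq3$ and $n-n_3$ orbits with $m=1$. Put
$$
\iota_1=1-m(O_1)(n-d),\qquad \iota_2=\dots=\iota_n=1.
$$
Since $2(n-d)$ is a nonnegative integer, (b) holds. The sum in \eqref{PH} equals $n-(n-d)+n_2/2=2-2g$, so (c) holds as well, and Theorem \ref{MainClass} applies.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{MainCirc}$]
The rotation action on $M$ is free and transverse, with quotient $\bC\bP^1$ \cite[Section 5]{ES17}. So Theorem \ref{MainCount} gives two umbilical circles. Proposition \ref{realize}, applied to the unit sphere with $n=2$ and $\iota_1=\iota_2=1$, gives an example with exactly two.
\end{proof}

We end with two remarks on smooth structures.

\begin{remark}\label{smoothtrue}
Let $M$ be smooth, with a transverse CR $U(1)$-action. Suppose that $|Q|$ is bounded below, near an umbilical orbit $O$, by a power of the distance to $O$. Then $\iota(O)\leq1$. Indeed, if $\tilde u$ is a Taylor polynomial of $u$ of sufficiently high degree, then $|P\tilde u-Pu|<|Pu|$ for small $z\neq0$. So $P\tilde u$ has an isolated zero of the same index. Theorem \ref{MainIndex} applies to a real-analytic hypersurface $\im w=F(z,\bar z)$ with $F_{z\bar z}=e^{\tilde u}$, and gives the claim. The lower bound \eqref{bound} therefore holds for every smooth $M$ whose isolated umbilical orbits all satisfy such an inequality.
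\end{remark}

\begin{remark}\label{smoothfalse}
Some condition of this kind is needed. Following the flat examples in \cite{AU26}, let $u=e^{-|z|^{-1/2}}V(1/z)$, which extends smoothly across $z=0$. In $D^3\bar Du$ the dominant term is the one where all derivatives fall on $V$, and the nonlinear terms in \eqref{P} are exponentially smaller. Thus
$$
Pu=e^{-|z|^{-1/2}}z^{-6}\bar z^{-2}\big(G(1/z)+o(1)\big).
$$
By \eqref{seed}, the origin is an isolated zero of index $2$. Starting from this local model on $\bC\bP^1$, Steps 2 and 4 in the proof of Proposition \ref{realize} produce a smooth, strictly pseudoconvex circular hypersurface with a single umbilical circle.
\end{remark}

\end{document}
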